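\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\hh}{\hat{h}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\step}[2]{\par\medskip\noindent\underline{\textbf{Step~#1:} #2}\par\nopagebreak\smallskip}

\begin{document}
\title{A short proof of the Uniform Mordell--Lang Conjecture}
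\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gao, Ge and K\"uhne proved that the points of a subvariety $X$ of an abelian variety $A$ lying in a group of rank $\rho$ are covered by $c^{1+\rho}$ cosets contained in $X$, where $c$ depends only on $\dim A$ and $\deg X$. We deduce this theorem from R\'emond's form of Vojta's inequality and classical facts. Two elementary arguments replace the deep inputs behind the uniformity. Non-degeneracy follows from separating holomorphic and antiholomorphic variables in a tangency equation, and the uniform Bogomolov bound follows from the product formula for one determinant. No functional transcendence, equidistribution or adelic line bundles are needed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We fix an algebraically closed field $F$ of characteristic zero and consider abelian varieties $A$ over $F$ equipped with an ample line bundle $L$. Subvarieties are closed and irreducible unless we say otherwise. A \emph{coset} is a subvariety $x+B$, where $x\in A(F)$ and $B$ is an abelian subvariety, possibly zero.

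Our purpose is to give a new proof of the following theorem of Gao, Ge and K\"uhne \cite[Thm.~1.1]{GGK}.

\begin{thm}[Uniform Mordell--Lang Conjecture]\label{ThmMain}
Given integers $g,d\ge 0$, there is a number $c=c(g,d)$ for which the following holds. If $\dim A\le g$, if $X\subseteq A$ is a subvariety with $\deg_LX\le d$, and if $\Gamma\subseteq A(F)$ is a subgroup of finite rank $\rho$, then $X(F)\cap\Gamma$ lies in a union of at most $c^{1+\rho}$ cosets contained in $X$.
\end{thm}

That finitely many cosets suffice is due to Faltings \cite{Fal91,Fal94}, with essential contributions by Vojta \cite{Voj} and Hindry \cite{Hin}. R\'emond \cite{RemV,RemD} made the method quantitative and obtained a bound involving the height of $A$. The height was eliminated by Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Kuh} for curves in their Jacobians, and in \cite{GGK} in general. The proof in \cite{GGK} rests on Gao's theorem on the Betti rank \cite{Gao}, hence on the mixed Ax--Schanuel theorem, and on K\"uhne's equidistribution theorem in families.

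Two further approaches have appeared recently. Han, Luo and Yu \cite{HLY} extend the theorem to semiabelian varieties. They use the geometric Zilber--Pink theorem for mixed Shimura varieties, adelic line bundles on quasi-projective varieties, and equidistribution. Lin, Lu and Yap \cite{LLY} reprove the height gap of \cite{GGK} by establishing the Bogomolov conjecture over globally valued fields, using Arakelov theory over adelic curves and non-archimedean measures; see also Hultberg \cite{Hul}.

The only deep result used below is R\'emond's version of Vojta's inequality (Theorem~\ref{ThmVojta}), on which \cite{GGK} also relies, as \cite{HLY} does on its semiabelian analogue. It concerns only points that are large compared with the heights of $A$ and $X$, so it leaves the problem of uniformity open. Everything needed for uniformity is proved here from classical facts.

\subsection{Admissible subvarieties and a first reduction}

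We say that $X$ \emph{generates} $A$ if $X-X$ lies in no proper abelian subvariety. We call $X$ \emph{admissible} if it has positive dimension, generates $A$, and has finite stabilizer. An induction on $\dim X$, carried out in \S\ref{SubsecInduction}, reduces Theorem~\ref{ThmMain} to the next statement.

\begin{thm}\label{ThmCover}
There is a number $c=c(g,d)$ such that, in the situation of Theorem~\ref{ThmMain} and for admissible $X$, the set $X(F)\cap \Gamma$ lies in a union of at most $c^{1+\rho}$ subvarieties $X'\subsetneq X$ with $\deg_LX'\le c$.
\end{thm}

\subsection{A gap principle on the Hilbert scheme}

A subset $\Sigma$ of a subvariety $X\subseteq\PP^n$ will be called \emph{$D$-thin} in $X$ if some form of degree $D$ vanishes on $\Sigma$ but not on $X$. Admissible subvarieties with bounded $g$ and $d$ fall into finitely many families $X_s\subseteq A_s\subseteq \PP^n$, each indexed by a constructible subset $\bS$ of a Hilbert scheme (\S\ref{SubsecHilb}). Write $h(s)$ for a Weil height on $\bS(\Qbar)$, put $h^+(s)=1+h(s)$, and let $\hh$ be the N\'eron--Tate height on $A_s(\Qbar)$.

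\begin{thm}[Gap Principle]\label{ThmGap}
For each such family there are $\varepsilon>0$ and $D\geq 1$ such that
\[
\{x\in X_s(\Qbar):\hh(x)\le\varepsilon\, h^+(s)\}
\]
is $D$-thin in $X_s$ for all $s\in\bS(\Qbar)$.
\end{thm}

This is a form of \cite[Thm.~1.2]{GGK} in which the height of the pair $(A,X)$ takes the place of the Faltings height of $A$. Applied to the translates of $X$, it makes Mumford's inequality unnecessary. This way of avoiding Mumford's inequality is due to Yuan \cite{YuanB,YuanV} for curves and to Han--Luo--Yu \cite{HLY} in general. Our contribution lies in the proof of Theorem~\ref{ThmGap}.

\subsection{Ideas of the proof}

As in \cite{DGH,Kuh,GGK}, we treat large and bounded values of $h(s)$ separately.

For large $h(s)$, the issue is to show that a fibered power of the family is non-degenerate. This comes down to showing that no non-zero tangent vector $u$ of the base has a horizontal lift, for the Betti foliation, that is tangent to the family all along $X_s$. The tangency equation is holomorphic in the point $z\in X_s$ apart from one linear term in $\bar z$, so $z$ and $\bar z$ may be varied independently. Varying $\bar z$ and using that $X_s$ generates $A_s$, we find that the image of the Kodaira--Spencer matrix of $u$ is everywhere tangent to $X_s$. As the stabilizer is finite, this matrix vanishes, and then so does $u$. The Betti form goes back to Mok \cite{Mok}, and the relation between Betti and Kodaira--Spencer maps is studied in \cite{ACZ}, but we do not know of an earlier appearance of this argument. The use of fibered powers over the Hilbert scheme is taken from \cite{GGK}. The passage from non-degeneracy to heights is the method of Habegger \cite{Hab} and of \cite{DGH}; we give it in full.

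For bounded $h(s)$, let $r=\dim X$ and $e=\dim(X-X)>r$. By the pigeonhole principle, many differences of small points of $X$ are $\delta$-close to the origin in a proportion $\gg\delta^{2r}$ of the complex embeddings. A determinant estimate shows that sufficiently general small points of $X-X$ can do this only in a proportion $\ll\delta^{2e}$. That difference maps contract the diagonal is the key to the proofs of Ullmo \cite{Ull} and Zhang \cite{Zha}. The closest predecessor of our argument is the work of David and Philippon \cite{DP98,DP02}, from which we borrow the concentration near the origin and the embedding $y\mapsto(y,My)$. We implement these ideas with an interpolation determinant in the manner of Bombieri--Pila \cite{BP} and Laurent \cite{Lau}. Only heights of points occur, and the degree of the exceptional set is bounded automatically.

\subsection{Outline of the article}

Section~\ref{SecPrelim} collects elementary lemmas. In \S\ref{SecHilb} we set up the families and prove non-degeneracy. Large and bounded heights are handled in \S\ref{SecSiu} and \S\ref{SecDet}, and the two cases are combined in \S\ref{SecGap}. In \S\ref{SecUML} we prove Theorems~\ref{ThmCover} and~\ref{ThmMain}. Working with coverings by thin sets, rather than counting points, lets us pass from $\Qbar$ to $F$ without a specialization theorem for $\Gamma$.

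\section{Preliminaries on degrees and heights}\label{SecPrelim}

Varieties over an algebraically closed field are identified with their sets of points. We regard $\Qbar$ as a subfield of $\CC$ and of $F$. The absolute logarithmic Weil height $h$ on projective or affine space is defined with the maximum norm $\|\cdot\|$.

\subsection{Thin sets and Hilbert functions}

A $D$-thin set is also $D'$-thin for every $D'\geq D$. The following observation plays the role of \cite[Lem.~4.3]{GGK}.

\begin{lemma}\label{LemProduct}
Let $X\subseteq\PP^n$ be a subvariety and $\Sigma\subseteq X$. Suppose that a multihomogeneous polynomial $R$, of degree at most $D$ in each of $m$ groups of variables, vanishes on $\Sigma^m$ but not on $X^m$. Then $\Sigma$ is $D$-thin in $X$.
\end{lemma}

\begin{proof}
Take the least $i\geq1$ such that $R$ is non-zero at some point of $X^i\times\Sigma^{m-i}$. Freeze all groups of variables except the $i$-th at that point. The resulting form vanishes on $\Sigma$ but not on $X$.
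\end{proof}

The Hilbert function of a subvariety $Y\subsetneq\PP^n$ of dimension $e$ satisfies
\begin{equation}\label{EqHF}
\HF_Y(k)\le\deg Y\binom{k+e}{e}\quad(k\ge1),\qquad
\HF_Y(k)\ge\deg Y\,\frac{(k/2)^e}{e!}\quad(k\ge2\deg Y).
\end{equation}
The first inequality is Chardin's \cite{Cha}. For the second, project $Y$ linearly onto a hypersurface of the same degree in $\PP^{e+1}$. This cannot increase the Hilbert function, and that of the hypersurface is $\sum_{0\le i<\deg Y}\binom{k-i+e}{e}$.

\subsection{Degree estimates}

Parts (i) and (ii) of the next lemma follow \cite[\S2.2]{GGK}, where the argument for (ii) is credited to Hindry.

\begin{lemma}\label{LemDegree}
Let $\dim A\le g$ and let $X,Y\subseteq A$ be subvarieties with $\deg_LX\le d$.
\begin{enumerate}
\item[(i)] We have $\deg_L(X\pm Y)\le 8^g\deg_LX\deg_LY$.
\item[(ii)] The abelian subvariety generated by $X-X$ is the sum of $g$ copies of $X-X$. Its degree is bounded in terms of $g$ and $d$.
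\item[(iii)] Suppose that $X$ generates $A$, and let $B$ be the identity component of $\Stab(X)$. Then $X=X'+B$ for a subvariety $X'$ of an abelian subvariety $B'$, where $B\cap B'$ is finite and $\deg_LX'$ is bounded in terms of $g$ and $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $f_\pm\colon Z=X\times Y\to A$ be the sum and the difference, $N=(L\boxtimes L)|_Z$, and $w=\dim f_\pm(Z)$. The classes $f_+^*L$ and $f_-^*L$ are nef, and their sum is numerically equivalent to $2N$. Since a general fiber of $f_\pm$ over its image has $N$-degree at least $1$,
\[
\deg_Lf_\pm(Z)\le(f_\pm^*L)^w\cdot N^{\dim Z-w}\le2^wN^{\dim Z}=2^w\binom{\dim Z}{\dim X}\deg_LX\deg_LY.
\]

(ii) The sums of $j$ copies of $X-X$ form an increasing chain of symmetric subvarieties. Their dimension grows until the chain becomes constant, so the $g$-th term is a group. Now apply (i) repeatedly.

(iii) By (ii) and Riemann--Roch, $L^{\otimes3}$ embeds $A$ in some $\PP^n$ with $n$ bounded. Each translate of $X$ is cut out set-theoretically by forms of degree at most $3^gd$, hence so is $\Stab(X)=\bigcap_{x\in X}(X-x)$. B\'ezout's inequality gives $\deg_LB\le(3^gd)^n$.

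Let $B'$ be the complement of $B$ with respect to $L$ \cite[\S5.3]{BL}. The addition $f\colon B\times B'\to A$ is an isogeny, and $f^*L$ is numerically equivalent to $L|_B\boxtimes L|_{B'}$. Moreover $B\cap B'$ lies in the kernel of the polarization $L|_B$, so $\deg f\le(\deg_LB)^2$. As $X=(X\cap B')+B$, some component $X'$ of $X\cap B'$ satisfies $X=X'+B$. Finally,
\[
\deg_LX'\le\deg_{f^*L}(B\times X')\le\deg f\cdot\deg_LX.\qedhere
\]
\end{proof}

\subsection{Heights}

\begin{lemma}\label{LemHeight}
Let $f\colon V\to W$ be a morphism between locally closed subsets of projective spaces over $\Qbar$. Then $h(f(v))\ll1+h(v)$ on $V$. If $f$ has finite fibers, then also $h(v)\ll1+h(f(v))$.
\end{lemma}

\begin{proof}
By Noetherian induction, it suffices to treat a dense open subset of an irreducible $V$. There the affine coordinates of $f(v)$ are fixed rational functions of those of $v$. If the fibers are finite, each affine coordinate of $v$ is a root of a monic polynomial whose coefficients are fixed rational functions of $f(v)$.
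\end{proof}

\section{Parameter spaces and non-degeneracy}\label{SecHilb}

Fix positive integers $g$, $l$ and $d$. The choices in \S\ref{SubsecFamily} and \S\ref{SubsecHilb} are made once for each such triple, so a constant depending on them depends only on $g,l,d$.

\subsection{Parameterizing abelian varieties}\label{SubsecFamily}

Consider the fine moduli space over $\Qbar$ of abelian varieties of dimension $g$ with a polarization of degree $l^2$ and a level structure of a fixed, sufficiently high level \cite[Thm.~7.9]{MFK}. On the universal abelian scheme, pull back the Poincar\'e bundle along the graph of the polarization, and let $\cL$ be the fourth power of the result. This bundle is symmetric and trivial along the zero section. On a fiber polarized by $L$ it is numerically equivalent to $L^{\otimes8}$ \cite[Prop.~6.10]{MFK}, and it defines a projectively normal embedding \cite[Thm.~7.3.1]{BL}.

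Let $\bB$ be the disjoint union of the members of a finite affine open cover of the moduli space, embedded as a closed subset of an affine space. Let $\cA\to\bB$ be the induced abelian scheme, with fibers $A_b$. For a fine enough cover, the direct image of $\cL$ has a basis $\xi_0,\dots,\xi_n$ giving an embedding $\cA\subseteq\bB\times\PP^n$ such that, in every fiber, the origin is $(1:0:\dots:0)$ and
\[
t=(\xi_1/\xi_0,\dots,\xi_g/\xi_0)
\]
is a system of local coordinates at the origin.

By the theorem of the cube and projective normality, there are forms $\Phi_{ij}$ of bidegree $(2,2)$ with coefficients in $\mathcal O(\bB)$ such that
\begin{equation}\label{EqAdd}
\xi_i(x+y)\,\xi_j(x-y)=\Phi_{ij}(x,y)
\end{equation}
as sections of $\cL^{\otimes2}\boxtimes\cL^{\otimes2}$. We record three consequences.

\begin{enumerate}
\item[(A1)] If $Q$ is a form of degree $D$, then $\xi_a(x+y)^DQ(x-y)$ is given on $A_b\times A_b$ by a form of bidegree $(2D,2D)$. In particular, if $\Sigma-P$ is $D$-thin in $X-P$, then $\Sigma$ is $2D$-thin in $X$: take $y=P$ and choose $a$ with $\xi_a\not\equiv0$ on $X+P$.
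\item[(A2)] The quartic forms $\Phi_{i0}(x,x)$ have no common zero on $\cA$ and represent multiplication by $2$. By iteration, multiplication by $M=2^j$ is represented everywhere on $\cA$ by forms of degree $M^2$ whose coefficients are polynomials of degree $O(M^2)$ in $b$.
\item[(A3)] We have the estimate of Silverman and Tate \cite{Sil}:
\[
|\hh(x)-h(x)|\ll1+h(b)\qquad(b\in\bB(\Qbar),\ x\in A_b(\Qbar)).
\]
Indeed, by the Nullstellensatz the $\Phi_{i0}(\xi,\xi)$ and the ideal of $\cA$ generate an ideal of $\mathcal O(\bB)[\xi]$ containing a power of each $\xi_j$. This and (A2) give $|h(2x)-4h(x)|\ll1+h(b)$, and Tate's telescoping sum concludes.
\end{enumerate}

\subsection{Parameterizing subvarieties}\label{SubsecHilb}

Subvarieties of $\PP^n$ of degree at most $d$ have only finitely many Hilbert polynomials \cite[\S2]{Gro}. Let $\bH\to\bB$ be the union of the relative Hilbert schemes of $\cA/\bB$ for these polynomials, and let $\sX\subseteq\cA_\bH$ be the universal family, with fibers $X_s\subseteq A_s$. We fix an embedding of the quasi-projective scheme $\bH$ in a projective space. This defines $h(s)$ and $h^+(s)=1+h(s)$.

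Let $\bS\subseteq\bH$ be the set of points over which the geometric fiber is integral and admissible. It is constructible: geometric integrality is a constructible condition, and so is admissibility, by Chevalley's theorem and Lemma~\ref{LemDegree}(ii). Translations preserve Hilbert polynomials, because $A_s$ is connected. Hence there is a morphism $\cA_\bH\to\bH$, written $(s,P)\mapsto s-P$, with $X_{s-P}=X_s-P$. If $s$ lies in $\bS$, then so does $s-P$.

We write $h(X)$ for the height of the Chow form of $X$. The \emph{Ueno locus} of $X$ consists of the points lying on a coset of positive dimension inside $X$, and $X^\circ$ denotes its complement in $X$.

\begin{lemma}\label{LemFamily}
The following hold uniformly for $s\in\bS(\Qbar)$, with image $b\in\bB(\Qbar)$.
\begin{enumerate}
\item[(i)] $h(b)\ll h^+(s)$ and $h(X_s)\ll h^+(s)$.
\item[(ii)] $\hh(P)\ll h^+(s)+h^+(s-P)$ for all $P\in A_s(\Qbar)$.
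\item[(iii)] The Ueno locus of $X_s$ is $D$-thin in $X_s$ for some $D$ independent of $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $\bS$ into finitely many locally closed pieces on which the Chow form of $X_s$ is given by a morphism. Then (i) follows from Lemma~\ref{LemHeight}. Over each piece, the morphism $(s,P)\mapsto(s,s-P)$ has finite fibers, since the stabilizers are finite. So (ii) follows from Lemma~\ref{LemHeight}, (A3) and (i).

For (iii) we check that the Ueno locus, which is closed by Kawamata \cite{Kaw}, is also closed in the family. Let $\partial_1,\dots,\partial_g$ be the invariant vector fields on $\cA/\bB$ dual to $dt$ at the origin. Consider the pairs $(x,v)\in\sX\times\PP^{g-1}$ such that $(\sum v_i\partial_i)^kf$ vanishes at $x$ for all $k\ge0$ and all local equations $f$ of $\sX$ in $\cA_\bH$. They form a closed set, whose projection $\sZ\subseteq\sX$ is closed. Over $\CC$, Taylor's formula shows that the condition on $(x,v)$ means $x+\exp(\CC v)\subseteq X_s$. The Zariski closure of $\exp(\CC v)$ is a non-zero abelian subvariety, so $\sZ_s$ is the Ueno locus.

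Now $\sZ_s(\CC)$ is the union of the closed sets $\{x:x+B\subseteq X_s\}$ over the countably many abelian subvarieties $B\ne0$. None of these sets is $X_s$, since $\Stab(X_s)$ is finite. Therefore $\sZ_s\ne X_s$, and one of the finitely many equations of $\sZ$ in $\bH\times\PP^n$ does not vanish on $X_s$.
\end{proof}

\subsection{Non-degeneracy}\label{SubsecNonDeg}

Over a small open subset of $\bB(\CC)$ we can write
\[
A_b(\CC)=\CC^g/(\Pi\,\ZZ^g+\tau(b)\,\ZZ^g),
\]
where $\Pi$ is a constant diagonal integer matrix. The period map $\tau$ is a local isomorphism to the Siegel upper half space, because the moduli space is fine \cite[Ch.~8]{BL}. With $z$ the coordinate on $\CC^g$, put
\[
\beta=(\tau-\bar\tau)^{-1}(z-\bar z),\qquad\theta=dz-d\tau\cdot\beta,\qquad
\omega=\sqrt{-1}\;{}^t\theta\wedge(\operatorname{Im}\tau)^{-1}\bar\theta .
\]
Translation by a period $\Pi p+\tau q$ adds $q$ to $\beta$ and $d\tau\cdot q$ to $dz$. So $\theta$ and the \emph{Betti form} $\omega$ descend to the abelian scheme over our open set. The $(1,1)$-form $\omega$ is semipositive and $[M]^*\omega=M^2\omega$. Its isotropic vectors are those killed by $\theta$; we call them \emph{horizontal}.

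Let $S\subseteq\bS$ be a smooth, irreducible, locally closed subvariety of $\bH$ of dimension $m\geq1$. Fix $s\in S(\CC)$ and pull these objects back to a neighborhood $U$ of $s$ in $S(\CC)$. A vector $u\in T_sS$ has exactly one horizontal lift at each point of $A_s$, namely $(u,d\tau(u)\beta)$. By flatness, $\sX_S\to S$ is smooth at every smooth point of $X_s$.

\begin{lemma}\label{LemKey}
If the horizontal lift of $u\in T_sS$ is tangent to $\sX_S$ at every smooth point of $X_s$, then $u=0$.
\end{lemma}

\begin{proof}
Lift a small coordinate ball in the smooth locus of $X_s$ to a submanifold $W\subseteq\CC^g$. Let $f$ run through holomorphic generators of the ideal of $\sX_S$ near $\{s\}\times W$. Write $\tau=\tau(s)$ and $\kappa=d\tau(u)$, a $g\times g$ matrix. The hypothesis says that
\begin{equation}\label{EqTangent}
\partial_uf(s,z)+\frac{\partial f}{\partial z}(s,z)\,\kappa\,(\tau-\bar\tau)^{-1}(z-\bar w)=0
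\end{equation}
whenever $z=w\in W$. The left side is holomorphic in $z\in W$ and antiholomorphic in $w\in W$. Such a function vanishes identically if it vanishes on the diagonal, as one sees from its power series. Thus \eqref{EqTangent} holds for all $z,w\in W$. Subtracting two instances gives
\begin{equation}\label{EqTangent2}
\frac{\partial f}{\partial z}(s,z)\,\kappa\,(\tau-\bar\tau)^{-1}\,\overline{(w-w')}=0\qquad(z,w,w'\in W).
\end{equation}

The differences $w-w'$ span $\CC^g$. Indeed, if a linear form $\lambda$ is constant on $W$, then the invariant differential $d\lambda$ restricts to zero on the whole smooth locus of $X_s$. Its pull-back under the alternating sum $X_s^{2g}\to A_s$ is then zero. This map is surjective by Lemma~\ref{LemDegree}(ii), so $\lambda=0$.

By \eqref{EqTangent2}, every vector $v$ in the image of $\kappa$ is therefore tangent to $W$ at all points. For small $\zeta\in\CC$, translation by $\zeta v$ then maps a non-empty open part of $W$ into $W$. By Zariski density it stabilizes $X_s$. Since the stabilizer is finite, $v=0$. Hence $\kappa=0$.

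It follows that $u$ maps to zero in the tangent space of $\bB$, so $u$ is tangent to the Hilbert scheme of the fixed variety $A_s$. The tangent space of that scheme at $s$ is $\operatorname{Hom}(\mathcal I_{X_s},\mathcal O_{X_s})$, and $u$ corresponds to the homomorphism $f(s,\cdot)\mapsto\partial_uf(s,\cdot)$. By \eqref{EqTangent} this homomorphism vanishes on $W$. As $X_s$ is integral, it vanishes everywhere, and $u=0$.
\end{proof}

We denote $m$-fold fibered powers by the exponent $[m]$. Over $U$, let $\omega_m$ be the sum of the pull-backs of $\omega$ under the $m$ projections of $\cA_S^{[m]}$.

\begin{prop}\label{PropNonDeg}
The restriction of $\omega_m$ to $\sX_S^{[m]}$ is positive definite at some smooth point above $s$.
\end{prop}

\begin{proof}
For a smooth point $x$ of $X_s$, let $K_x\subseteq T_sS$ be the complex subspace of vectors whose horizontal lift at $x$ is tangent to $\sX_S$. These subspaces have zero intersection by Lemma~\ref{LemKey}. As $\dim T_sS=m$, there are $x_1,\dots,x_m$ with $K_{x_1}\cap\dots\cap K_{x_m}=0$. Consider an isotropic tangent vector of $\sX_S^{[m]}$ at the smooth point $(x_1,\dots,x_m)$. Its $m$ components are horizontal lifts of the same $u\in T_sS$, and $u$ lies in every $K_{x_i}$. So $u=0$, and the vector is zero.
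\end{proof}

\section{Applying Siu's inequality}\label{SecSiu}

\begin{prop}\label{PropLarge}
There are $c_1,c_2>0$ and $D\ge1$ such that, for all $s\in\bS(\Qbar)$, the set $\{x\in X_s(\Qbar):\hh(x)\le c_1h(s)-c_2\}$ is $D$-thin in $X_s$.
\end{prop}

Siu's inequality \cite[Thm.~2.2.15]{Laz} states that if $G$ and $G'$ are nef divisors on a projective variety of dimension $e$ and $G^e>e\,G^{e-1}\cdot G'$, then $G-G'$ is big.

\begin{proof}
By Noetherian induction, it suffices to treat the points of some dense open subset of a given irreducible locally closed $S\subseteq\bS$. If $S$ is a point, a large $c_2$ makes the set empty. So assume that $S$ is smooth and affine of dimension $m\ge1$. By Lemma~\ref{LemHeight}, we may compute $h(s)$ with a closed embedding of $S$ in an affine space, which we complete to $\PP^a$.

The scheme $Y=\sX_S^{[m]}$ is integral, being flat over $S$ with geometrically integral fibers. Let $e=\dim Y$. For a power $M$ of $2$, let $Y_M$ be the closure of $Y$ under the embedding
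\[
Y\longrightarrow\PP^a\times(\PP^n)^m\times(\PP^n)^m,\qquad(s,\mathbf x)\longmapsto(s,\mathbf x,M\mathbf x).
\]
On $Y_M$, let $E$ be the hyperplane class of $\PP^a$, and let $G$ be the sum of $E$ and the hyperplane classes of the last $m$ factors. Both are base point free. Implied constants below do not depend on $M$.

\step{1}{We have $G^e\gg M^{2e}$}

Let $\alpha$ be the K\"ahler form on $\cA_S^{[m]}\subseteq\PP^a\times(\PP^n)^m$ given by the sum of the Fubini--Study forms. Take $U$ as in \S\ref{SubsecNonDeg}, and a relatively compact open neighborhood $U'\subseteq U$ of the point chosen there. By compactness, $\alpha\ge\gamma\,\omega_m$ above $U'$ for some $\gamma>0$. Hence $[M]^*\alpha\ge\gamma M^2\omega_m$ above $U'$, and
\[
G^e=\int_{Y(\CC)}([M]^*\alpha)^e\ge(\gamma M^2)^e\int_{Y(\CC)|_{U'}}\omega_m^e .
\]
The last integral is positive by Proposition~\ref{PropNonDeg}.

\step{2}{We have $G^{e-1}\cdot E\ll M^{2e-2}$}

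By Bertini's theorem, this number counts the common zeros on $Y_M$ of one general linear form in $(1,s)$ and $e-1$ general multilinear forms in $(1,s),Mx_1,\dots,Mx_m$. These zeros lie in any prescribed dense open subset of $Y$, for instance in a fixed standard affine chart. There, by (A2), the multilinear forms become polynomials of degree $O(M^2)$ in $(s,\mathbf x)$. B\'ezout's inequality gives the bound.

\step{3}{Passing to heights}

By (A3) and Lemma~\ref{LemHeight}, there is a positive integer $C$, independent of $M$, such that the height attached to $G$ satisfies
\[
h_G(s,\mathbf x)=h(s)+\sum_{i}h(Mx_i)\le M^2\sum_i\hh(x_i)+C\,(1+h(s))
\]
on $Y(\Qbar)$. By Steps 1 and 2 and Siu's inequality, we can fix $M$ so that $G-(C+1)E$ is big. A multiple of this divisor is effective, so $h_G-(C+1)h(s)$ is bounded below outside a proper closed subset of $Y$. Choose a polynomial $R(s,\mathbf x)$, homogeneous in each $x_i$, that vanishes on this subset but not on $Y$. Then, for some $C'>0$,
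\[
h(s)<M^2\sum_i\hh(x_i)+C'\qquad\text{for all }(s,\mathbf x)\in Y(\Qbar)\text{ with }R(s,\mathbf x)\ne0 .
\]
Consequently $R(s,\cdot)$ vanishes on $\Sigma_s^m$, where $\Sigma_s=\{x\in X_s(\Qbar):mM^2\hh(x)\le h(s)-C'\}$. For $s$ in a dense open subset of $S$, it does not vanish on $X_s^m$. For those $s$, Lemma~\ref{LemProduct} shows that $\Sigma_s$ is $D$-thin, with $D$ depending only on $R$.
\end{proof}

\section{Applying the product formula}\label{SecDet}

\begin{prop}\label{PropBounded}
For every $h_0\ge1$ there are $\varepsilon_0>0$ and $D\geq 1$ with the following property. If $b\in\bB(\Qbar)$ satisfies $h(b)\le h_0$ and $X\subseteq A_b$ is an admissible subvariety of degree at most $d$ in $\PP^n$, then $\{x\in X(\Qbar):\hh(x)\le\varepsilon_0\}$ is $D$-thin in $X$.
\end{prop}

\begin{proof}
Put $Y=X-X$, $r=\dim X$ and $e=\dim Y$. Then $\deg Y\le8^gd^2$ by Lemma~\ref{LemDegree}(i). Also $e>r$, for otherwise $Y=X-x$ for every $x\in X$, and $Y$ would stabilize $X$. As there are finitely many pairs $(r,e)$, we may fix one.

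We use a small real number $\delta>0$ and an integer $M\ge1/\delta$, to be chosen in Step~5, and set
\[
\Sigma=\{x\in X(\Qbar):\hh(x)\le M^{-2}\}.
\]
All implied constants, and $C_1,C_2$ below, depend only on $g,l,d,h_0$. In particular they are independent of $\delta$, $M$, $b$ and $X$.

\step{1}{Conjugates in a compact set}

Let $\mu$ be the Haar probability measure on $\mathrm{Gal}(\Qbar/\QQ)$. Every integral against $\mu$ below is just an average over the complex embeddings of a number field. Let $K$ be a number field over which the data of \S\ref{SubsecFamily} are defined. Call $\sigma$ \emph{good} if it is the identity on $K$ and $\log^+\|\sigma b\|\le2[K:\QQ]h_0$. Since $\int\log^+\|\sigma b\|\,d\mu\le h_0$, the good elements have measure at least $1/(2[K:\QQ])$. For good $\sigma$, the point $\sigma b$ lies in a fixed compact set $\Omega\subseteq\bB(\CC)$, and $\sigma X\subseteq A_{\sigma b}$.

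For $b'\in\Omega$, write $A_{b'}(\CC)=V/\Lambda$. Give $V$ the norm $|z|^2=\frac\pi2H(z,z)$, where $H$ is the hermitian form of $\cL$, and give $A_{b'}(\CC)$ the induced distance. The embedding in $\PP^n$ is given by a vector $\Theta\colon V\to\CC^{n+1}\setminus\{0\}$ of canonical theta functions, normalized by $\Theta(0)=(1,0,\dots,0)$. By their functional equation, $\log\|\Theta(z)\|-|z|^2$ is $\Lambda$-periodic \cite[\S3.2]{BL}. All these data vary continuously with $b'$. Compactness thus gives, uniformly on $\Omega$,
\begin{equation}\label{EqTheta}
\log\|\Theta(z)\|=|z|^2+O(1)\qquad(z\in V).
\end{equation}
For the same reason, a ball of fixed radius about $0\in V$ injects into $A_{b'}(\CC)$, and on it $t$ is a holomorphic chart satisfying $|z|\ll\|t\|\ll|z|$, whose image contains a fixed polydisc about $0$. We take $\delta$ small compared with these fixed radii.

\step{2}{Differences close to the origin}

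Let $\sigma$ be good. By Wirtinger's theorem, the $2r$-dimensional volume of $\sigma X(\CC)$ is a constant multiple of $\deg X$. By Lelong's inequality, the part of $\sigma X(\CC)$ within distance $\delta/4$ of any of its points has volume $\gg\delta^{2r}$; see \cite[\S\S13--15]{Chi} for both facts. Taking a maximal $\delta/2$-separated subset, we can therefore partition $\sigma X(\CC)$ into at most $\nu$ sets of diameter at most $\delta$, where $\nu\ll\delta^{-2r}$ is an integer independent of $b$, $X$ and $\sigma$.

For $y\in Y(\Qbar)$, let $\cG(y)$ be the set of good $\sigma$ such that $\sigma y$ is within distance $\delta$ of the origin. Put
\[
p=\frac1{4\nu[K:\QQ]}\gg\delta^{2r},\qquad\Sigma'=\{y\in\Sigma-\Sigma:\mu(\cG(y))\ge p\}.
\]

\noindent\textbf{Claim:} If $\Sigma'$ is $D'$-thin in $Y$, then $\Sigma$ is $4\nu D'$-thin in $X$.
\smallskip

Let $x_1,\dots,x_{2\nu}\in\Sigma$. For each good $\sigma$, at least $\nu$ pairs $i<j$ have $\sigma x_i$ and $\sigma x_j$ in the same set of the partition, and then $\sigma\in\cG(x_i-x_j)$. There are fewer than $2\nu^2$ pairs in all. Integrating over $\sigma$, we see that $x_i-x_j\in\Sigma'$ for some $i<j$.

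Now let $Q$ be a form of degree $D'$ vanishing on $\Sigma'$ but not on $Y$, and choose $a$ with $\xi_a\not\equiv0$ on $X+X$. The product
\[
\prod_{1\le i<j\le2\nu}\xi_a(x_i+x_j)^{D'}Q(x_i-x_j)
\]
vanishes on $\Sigma^{2\nu}$ but not on the irreducible variety $X^{2\nu}$. By (A1) it has degree at most $4\nu D'$ in each $x_i$. The claim follows from Lemma~\ref{LemProduct}.

\step{3}{A determinant and its lower bound}

Embed $A_b$ by $\iota(y)=y\otimes My$, the Segre product of $y$ and $My$. Then $\iota^*\mathcal O(1)\cong\cL^{\otimes(M^2+1)}$, so $\iota(Y)$ has degree $(M^2+1)^e\deg Y$. By \eqref{EqHF} there is an integer $k\geq1$, depending only on $M,g,d$, such that $N=\HF_{\iota(Y)}(k)$ satisfies
\begin{equation}\label{EqN}
N\gg(kM^2)^e\qquad\text{and}\qquad\log(4N)\le k .
\end{equation}
Put $D'=k(M^2+1)$, and \emph{assume that $\Sigma'$ is not $D'$-thin in $Y$}.

Let $\psi=(\psi_1,\dots,\psi_N)$ be a column of monomials of degree $k$ that are linearly independent on $\iota(Y)$. By projective normality, each $\psi_i\circ\iota$ is given on $A_b$ by a form of degree $D'$. Our assumption thus implies that the $\psi_i$ stay linearly independent on $\iota(\Sigma')$. So there are $y_1,\dots,y_N\in\Sigma'$, and coordinate vectors $\mathbf y_j$ of the points $\iota(y_j)$, with
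\[
\Delta=\det\bigl(\psi(\mathbf y_1),\dots,\psi(\mathbf y_N)\bigr)\in\Qbar^\times .
\]
For each $\sigma$, let $\Delta_\sigma$ be the determinant whose columns are $\psi(\sigma\mathbf y_j)/\|\sigma\mathbf y_j\|^k$. All its entries have absolute value at most $1$.

Since $\hh(y_j)\le4M^{-2}$, (A3) gives $h(\mathbf y_j)=h(y_j)+h(My_j)\ll1$. At each finite place $v$ we have $|\Delta|_v\le\prod_j\|\mathbf y_j\|_v^k$. The product formula now yields
\begin{equation}\label{EqLower}
-\int\log|\Delta_\sigma|\,d\mu\le k\sum_jh(\mathbf y_j)\ll kN .
\end{equation}

\step{4}{The upper bound}

Let $J_\sigma=\{j:\sigma\in\cG(y_j)\}$. By the definition of $\Sigma'$,
\begin{equation}\label{EqJ}
\int\#J_\sigma\,d\mu\ge pN .
\end{equation}
Fix a good $\sigma$ and work in the chart $t$ on $A_{\sigma b}(\CC)$. For $j\in J_\sigma$, the coordinate vector $t_j$ of $\sigma y_j$ satisfies $\|t_j\|\le C_1\delta$. On the polydisc $\|t\|\le2C_1\delta$, consider the holomorphic map
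\[
\varphi(t)=\psi\bigl(\Theta(z)\otimes\Theta(Mz)\bigr)\in\CC^N,\qquad z=z(t).
\]
By \eqref{EqTheta} and $M\delta\ge1$, we have $\log\|\varphi\|\le O(kM^2\delta^2)$ on this polydisc. Again by \eqref{EqTheta}, for $j\in J_\sigma$ the $j$-th column of $\Delta_\sigma$ is $\lambda_j\varphi(t_j)$, where $\lambda_j\in\CC$ and $\log|\lambda_j|\le O(k)$.

Let $\varphi_T$ be the sum of the terms of total degree less than $T$ in the Taylor series of $\varphi$ at $0$. Cauchy's estimate for $\zeta\mapsto\varphi(\zeta t_j)$ on the disc $|\zeta|\le2$ gives, for some $C_2\ge1$,
\[
\|\lambda_j(\varphi-\varphi_T)(t_j)\|\le2^{1-T}|\lambda_j|\sup\|\varphi\|\le2^{-T+C_2kM^2\delta^2}.
\]
We take $T=\lceil2C_2kM^2\delta^2\rceil$. Each column with $j\in J_\sigma$ is then the sum of a remainder of norm at most $2^{-T/2}$ and a main term $\lambda_j\varphi_T(t_j)$, whose norm is consequently at most $2$.

The entries of $\varphi_T$ are forms of degree $T$ in $\xi_0,\dots,\xi_n$ divided by $\xi_0^T$, and they are evaluated at points of $\sigma Y$. Hence the matrix of main terms has rank at most $R=\HF_Y(T)$. By \eqref{EqHF} and \eqref{EqN},
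\begin{equation}\label{EqR}
R\ll T^e\ll\delta^{2e}N .
\end{equation}
Expand $\Delta_\sigma$ by multilinearity into at most $2^N$ determinants. A non-zero one contains at most $R$ main terms, and so at least $\#J_\sigma-R$ remainders. Therefore
\begin{equation}\label{EqUpper}
|\Delta_\sigma|\le4^N\,N!\;2^{-(\#J_\sigma-R)T/2}.
\end{equation}
If $\sigma$ is not good, then $J_\sigma$ is empty and \eqref{EqUpper} holds trivially.

\step{5}{Choice of the parameters}

As $e>r$ and $p\gg\delta^{2r}$, the bound \eqref{EqR} allows us to fix $\delta$, depending only on $g,l,d,h_0$, so that $R\le pN/2$ whatever the value of $M\geq1/\delta$. Integrate the logarithm of \eqref{EqUpper}, and use \eqref{EqN}, \eqref{EqLower} and \eqref{EqJ}. This gives
\[
\frac{\log2}{4}\,pNT\le N\log(4N)-\int\log|\Delta_\sigma|\,d\mu\ll kN .
\]
Since $pT\gg kM^2\delta^{2r+2}$, we obtain $M^2\delta^{2r+2}\ll1$. Fix $M$, depending only on $g,l,d,h_0$, so large that this fails. Then the assumption of Step~3 is false, so $\Sigma'$ is $D'$-thin in $Y$. By the claim in Step~2, the proposition holds with $\varepsilon_0=M^{-2}$ and $D=4\nu D'$.
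\end{proof}

\section{Proof of the gap principle (Theorem~\ref{ThmGap})}\label{SecGap}

Take $c_1,c_2$ from Proposition~\ref{PropLarge} and put $c_3=\max\{1,2c_2/c_1\}$. If $h(s)\ge c_3$, then $c_1h(s)-c_2\ge c_1h^+(s)/4$, and we use that proposition. If $h(s)<c_3$, then Lemma~\ref{LemFamily}(i) bounds the height of the image of $s$ in $\bB$ by a constant $h_0$, and we use Proposition~\ref{PropBounded}. The theorem follows with
\[
\varepsilon=\min\Bigl\{\frac{c_1}4,\ \frac{\varepsilon_0}{1+c_3}\Bigr\}
\]
and the larger of the two values of $D$. \qed

\section{Proof of the uniform Mordell--Lang conjecture (Theorem~\ref{ThmMain})}\label{SecUML}

We first prove Theorem~\ref{ThmCover} for the members of one family.

\begin{prop}\label{PropCover}
There are positive integers $C$ and $D$, depending only on $g,l,d$, with the following property. For every $s\in\bS(F)$ and every subgroup $\Gamma\subseteq A_s(F)$ of rank at most $\rho$, the set $X_s(F)\cap\Gamma$ is a union of at most $C^{1+\rho}$ sets that are $D$-thin in $X_s$.
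\end{prop}

\subsection{The inequality of Vojta and R\'emond}

Let $A\subseteq\PP^n$ be an abelian variety over $\Qbar$, embedded by a basis of sections of the fourth power of a symmetric ample line bundle. Let $c_{\mathrm{NT}}$ be a bound for $|\hh-h|$ on $A(\Qbar)$, and let $h_1$ be the height of the family of all coefficients of forms $\Phi_{ij}$ satisfying \eqref{EqAdd} on $A$. Write $|x|=\hh(x)^{1/2}$ and $\langle\cdot,\cdot\rangle$ for the associated bilinear form.

\begin{thm}[{R\'emond \cite[Thms.~1.1 and 1.2]{RemV}}]\label{ThmVojta}
There is a number $c=c(n,d)>1$ such that, for every subvariety $X\subseteq A$ of dimension $r\geq1$ and degree at most $d$, no points $x_0,\dots,x_r\in X^\circ(\Qbar)$ satisfy both
\[
\langle x_i,x_{i+1}\rangle\ge\Bigl(1-\frac1c\Bigr)|x_i|\,|x_{i+1}|,\qquad|x_{i+1}|\ge c\,|x_i|\qquad(0\le i<r)
\]
and $|x_0|^2\ge c\max\{1,h(X),h_1,c_{\mathrm{NT}}\}$.
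\end{thm}

The usual normalizations of these heights differ by amounts bounded in terms of $n$ and $d$, which does not affect the statement. For $X_s\subseteq A_s$ with $s\in\bS(\Qbar)$, the maximum is $\ll h^+(s)$. This follows from Lemma~\ref{LemFamily}(i), from (A3), and from the fact that the coefficients of the $\Phi_{ij}$ are regular functions on $\bB$. After enlarging $c$ in terms of $g,l,d$, we may thus replace the last condition by $|x_0|\ge c\,h^+(s)^{1/2}$.

\subsection{Proof of Proposition~\ref{PropCover} over $\Qbar$}

Replace $s$ by $s-P_0$, where $P_0\in\Gamma$ is chosen so that $h^+(s-P_0)$ is within a factor $2$ of its infimum. By (A1), this costs only a factor $2$ in $D$. We then have $h^+(s)\le2h^+(s-P)$ for all $P\in\Gamma$. Write $X=X_s$, $r=\dim X$ and $R_*=h^+(s)^{1/2}$. By Lemma~\ref{LemFamily}(ii),
\[
\max\{R_*,|P|\}^2\ll h^+(s-P)\qquad(P\in\Gamma).
\]
Apply Theorem~\ref{ThmGap} to $s-P$ and translate back using (A1). We obtain $\eta>0$ and $D$, depending only on $g,l,d$, such that
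\begin{equation}\label{EqBall}
\bigl\{x\in X(\Qbar):|x-P|\le\eta\max\{R_*,|P|\}\bigr\}\quad\text{is $D$-thin in $X$ for all }P\in\Gamma .
\end{equation}
By Lemma~\ref{LemFamily}(iii), we may assume that the Ueno locus is $D$-thin too. It remains to cover $X^\circ(\Qbar)\cap\Gamma$.

We work in the Euclidean space $\Gamma\otimes\mathbb R$. Comparing volumes shows that a subset of a ball of radius $R$ is covered by at most $(1+2R/R')^\rho$ balls of radius $R'$ centered at points of that subset. By \eqref{EqBall}, the points with $|x|\le cR_*$ are therefore covered by at most $(1+2c/\eta)^\rho$ thin sets.

The same covering bound, applied to the unit sphere, divides the non-zero vectors into at most $(1+\sqrt{8c})^\rho$ cones in each of which $\langle x,y\rangle\ge(1-1/c)|x||y|$. Let $E_0$ be the set of points of $X^\circ(\Qbar)\cap\Gamma$ in one cone with $|x|\ge cR_*$. As long as $E_i$ is non-empty, put
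\[
R_i=\inf_{x\in E_i}|x|,\qquad E_{i+1}=\{x\in E_i:|x|\ge2cR_i\},
\]
and pick $x_i\in E_i$ with $|x_i|\le2R_i$. Then $|x_{i+1}|\geq c|x_i|$, so Theorem~\ref{ThmVojta} shows that some $E_i$ with $i\le r$ is empty. On $E_i\setminus E_{i+1}$ we have $R_i\le|x|\le2cR_i$. This set is thus covered by at most $(1+4c/\eta)^\rho$ balls of radius $\eta R_i$ centered at its own points, and these meet $X$ in thin sets by \eqref{EqBall}.

In total we have used at most
\[
1+(1+2c/\eta)^\rho+g\,(1+\sqrt{8c})^\rho(1+4c/\eta)^\rho\le C^{1+\rho}
\]
thin sets, for a suitable $C$. \qed

\subsection{Passing from $\Qbar$ to $F$}

We prove Proposition~\ref{PropCover} over $F$ with the same $C$ and $D$. First take finitely many points $x_1,\dots,x_k\in X_s(F)\cap\Gamma$. The $F$-point $(s,x_1,\dots,x_k)$ of the fibered power $\sX^{[k]}$ lies over the generic point of a subvariety $W\subseteq\sX^{[k]}$ defined over $\Qbar$.

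For $I\subseteq\{1,\dots,k\}$, consider the condition that $\{x_i:i\in I\}$ be $D$-thin in $X_s$. By elimination of quantifiers, it defines a constructible subset of $\sX^{[k]}$, the same for all algebraically closed fields containing $\Qbar$. Hence a general point $(s',x'_1,\dots,x'_k)\in W(\Qbar)$ has $s'\in\bS$ and satisfies this condition for exactly the same sets $I$. Every relation $\sum a_ix_i=0$ with $a_i\in\ZZ$ holds on all of $W$, so the $x_i'$ generate a group of rank at most $\rho$. By the case of $\Qbar$, the indices can be colored with $C^{1+\rho}$ colors so that the $x_i'$ of each color form a $D$-thin set. The same is then true of the $x_i$.

Now consider the compact space of all colorings of $X_s(F)\cap\Gamma$ with $C^{1+\rho}$ colors. For each finite subset, the colorings that split it into $D$-thin sets form a closed set, which we have just shown to be non-empty. These closed sets have the finite intersection property, so some coloring lies in all of them. Each of its color classes has only $D$-thin finite subsets. Such a class is itself $D$-thin: the forms of degree $D$ make up a finite-dimensional space, so those vanishing on the class are exactly those vanishing on a suitable finite subset. This proves Proposition~\ref{PropCover}. \qed

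\begin{proof}[Proof of Theorem~\ref{ThmCover}]
We may assume $\dim A=g$. Since $X$ generates $A$, Lemma~\ref{LemDegree}(ii) bounds $l=\deg_L(A)/g!$ in terms of $g$ and $d$. The polarization defined by $L$ has degree $l^2$. After choosing a level structure, we can therefore identify $(A,X)$ with $(A_s,X_s)$ for some $s\in\bS(F)$, where $\bS$ is attached to one of finitely many triples $(g,l,8^gd)$. Apply Proposition~\ref{PropCover}. Each $D$-thin set lies in a proper hypersurface section of $X$. By B\'ezout's inequality, the degrees of the components of this section add up to at most $8^gdD$, and their degrees with respect to $L$ are no larger.
\end{proof}

\subsection{From Theorem~\ref{ThmCover} to Theorem~\ref{ThmMain}}\label{SubsecInduction}

We show by induction on $r$ that Theorem~\ref{ThmMain} holds for $\dim X\le r$ with a constant $c_r(g,d)\geq1$. A point is a coset, so we can take $c_0(g,d)=1$.

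Let $\dim X=r\ge1$, and assume that $X(F)\cap\Gamma$ is not empty. After translating by one of its points we have $0\in X$, hence $X\subseteq X-X$. Replace $A$ by the abelian subvariety generated by $X-X$, and $\Gamma$ by its intersection with that subvariety. Now $X$ generates $A$.

If $\Stab(X)$ is finite, then $X$ is admissible. Apply the induction hypothesis to each subvariety given by Theorem~\ref{ThmCover}. With $c$ the constant of that theorem, we get a covering by at most $(c\cdot c_{r-1}(g,\lceil c\rceil))^{1+\rho}$ cosets contained in $X$.

Otherwise write $X=X'+B$ with $X'\subseteq B'$ as in Lemma~\ref{LemDegree}(iii). Then $\dim X'=r-\dim B<r$, and $\deg_LX'\le d'$ for some integer $d'=d'(g,d)$. The group $\Gamma'=B'(F)\cap(\Gamma+B(F))$ maps with finite kernel into the image of $\Gamma$ in $A/B$, so its rank is at most $\rho$. By induction, $X'(F)\cap\Gamma'$ is covered by at most $c_{r-1}(g,d')^{1+\rho}$ cosets $Z_i\subseteq X'$. Every $x\in X(F)\cap\Gamma$ can be written as $x'+y$ with $x'\in X'(F)$ and $y\in B(F)$, and then $x'\in\Gamma'$. So the cosets $Z_i+B\subseteq X$ cover $X(F)\cap\Gamma$.

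This completes the induction, and Theorem~\ref{ThmMain} holds with $c(g,d)=c_g(g,d)$. \qed

\end{document}
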